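\documentclass[a4paper,11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs,hyperref}

\renewcommand{\div}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}^2}
\newcommand{\II}{\mathrm{II}}
\newcommand{\arc}{\mathbf{c}}
\newcommand{\gm}{\gamma^{\mathrm m}}
\newcommand{\gc}{\gamma^{\mathrm c}}
\newcommand{\dn}{\partial_{\mathrm{out}}}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}

\begin{document}

\title[Four degenerate slopes]{Failure of $C^1$--regularity for diffusions with four degenerate slopes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
\noindent We show that solutions of an elliptic equation in dimension $d\ge3$ may fail to be differentiable when ellipticity is lost at only four values of the gradient. Given four non-coplanar points, we construct a uniformly convex $C^1$ integrand, smooth away from these points, with a Lipschitz minimizer that is not $C^1$. This settles the three-dimensional case of a question of De Silva and Savin and confirms a conjecture of Mooney. Together with Mooney's regularity theorem, it characterizes the finite degeneracy sets that preserve differentiability: they are those contained in a two-dimensional plane. The gradient image of the solution is obtained by doubling a minimal disc in a tetrahedron and closing the result with four horns, whose cross-sections move by curve shortening flow.
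\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the differentiability of Lipschitz solutions of
\[
\mathscr F(Du,D^2u)=0\quad\mbox{in }B_1\subset\R^d,
\]
when the ellipticity of $\mathscr F$ is allowed to fail for gradients in a closed set $Z$. The variational model is
\begin{equation}\label{EL}
\div\big(DW(Du)\big)=0,
\end{equation}
with $W$ convex. Its Lipschitz weak solutions are the Lipschitz local minimizers of $\int W(Du)\,dx$.

If $Z$ is one point, a dichotomy is available: either the gradient is close to that point, and so is almost constant, or the equation is elliptic. For the model $\sigma(|Du|)F(D^2u)=f$, with $F$ uniformly elliptic, Imbert and Silvestre \cite{IS} proved $C^{1,\alpha}$ estimates when $\sigma$ is a power. Andrade, Pellegrino, Pimentel and Teixeira \cite{APPT} asked how much degeneracy differentiability can withstand, and obtained $C^1$ estimates whenever $\sigma^{-1}$ is Dini continuous. Related arguments control the gradient outside a convex degeneracy set, see \cite{CF} and \cite{AST}.

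Once $Z$ has several points the dichotomy is not enough, because the gradient might jump from one of them to another. This leads to a basic question: can the loss of ellipticity at \emph{finitely many} slopes produce a singularity?

For a finite set $Z$, let $\mathscr W(Z)$ be the class of convex functions $W\in C^1(\R^d)\cap C^2(\R^d\setminus Z)$ with $D^2W>0$ outside $Z$. De Silva and Savin \cite{DS} asked whether strict convexity of $W$ forces Lipschitz minimizers to be $C^1$, and proved that this is so for $W\in\mathscr W(Z)$ when $d=2$; see \cite{LL,LT} for later work in the plane. Mooney \cite[Theorem 2.1]{M1} proved the same in every dimension, provided $Z$ lies in a two-dimensional affine plane. He also found a singular minimizer in $\R^4$, for a strictly convex integrand that degenerates on a two-dimensional torus. In $\R^3$, the example of Mooney and Savin \cite{MS} has a degeneracy set with non-empty interior. To our knowledge, the question of De Silva and Savin has remained open for $d=3$, and the case of finite $Z$ for every $d\ge3$. Mooney conjectured that there is a singular minimizer in $\R^3$ for which $Z$ consists of four non-coplanar points; see \cite[Section 2]{M1} and the survey \cite{M2}. Our main result proves this.

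\begin{theorem}[Singular minimizers]\label{main}
Let $d\ge3$ and let $Z\subset\R^d$ consist of four points not contained in a two-dimensional plane. There is a uniformly convex function $W\in C^1(\R^d)\cap C^\infty(\R^d\setminus Z)$, equal to a quadratic polynomial outside a compact set, such that \eqref{EL} has a weak solution $u$ in $\R^d$ that is Lipschitz, positively homogeneous of degree one, and not linear. In particular, $u$ is not differentiable at the origin. If $d=3$, then $u\in C^\infty(\R^3\setminus\{0\})$.
\end{theorem}

By the results just quoted, neither the dimension nor the number of points can be lowered. In fact, Theorem \ref{main} and \cite[Theorem 2.1]{M1} give a complete answer to the question above for \eqref{EL}.

\begin{corollary}
Let $Z\subset\R^d$ be finite. Lipschitz solutions of \eqref{EL} are of class $C^1$ for every $W\in\mathscr W(Z)$ if, and only if, $Z$ is contained in an affine subspace of dimension at most two.
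\end{corollary}

The same function $u$ marks a limit of the non-variational theory. If the diffusion agent $F$ may depend on the gradient, then no condition on the law of degeneracy $\sigma$ yields differentiability, even when the ellipticity ratio of $F$ blows up at only four slopes, and more slowly than any power.

\begin{theorem}[Non-variational form]\label{nondiv}
Let $d=3$, and let $Z$ and $u$ be as constructed in Theorem \ref{main}. There is a smooth field $A$ of symmetric matrices on $\R^3\setminus Z$ such that, for every $\varepsilon>0$ and some $c_\varepsilon>0$,
\[
c_\varepsilon\min\{1,\dist(p,Z)\}^{\varepsilon}\,I\le A(p)\le I ,
\]
and such that, for every modulus of continuity $\sigma$, the function $u$ is a viscosity solution of
\[
\sigma\big(\dist(Du,Z)\big)\,\tr\big(A(Du)D^2u\big)=0\quad\mbox{in }\R^3 .
\]
The operator is understood to be zero for gradients in $Z$.
\end{theorem}

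Three dimensions are rigid for homogeneous solutions. Han, Nadirashvili and Yuan \cite{HNY} showed that one-homogeneous solutions of uniformly elliptic equations in $\R^3$ are linear; see \cite{GM} for a sharp version. Non-linear one-homogeneous functions whose Hessian is indefinite wherever it is non-zero were found by Martinez-Maure \cite{MM}, and smooth ones by Panina \cite{P}. The gradient image in \cite{MM} is a saddle surface with four horns, whose cross-sections are figure-eight curves. The idea of looking for a minimizer of this shape is due to Mooney, who reported that an integrand can be built locally and singled out its global construction as the difficulty. We do not use the surfaces of \cite{MM,P}. Instead, we construct the surface and the integrand together.

Let us outline how. The equation sees only the values of $DW$ on the gradient image $E$ of $u$. It is therefore enough to prescribe $W$ and $DW$ on $E$, subject to the equation and to a convexity inequality between pairs of points. The set $E$ is made of a central body and four horns.

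The central body, built in Section \ref{body}, lies in a regular tetrahedron and meets each face orthogonally along a figure-eight. It consists of two nearby copies of a minimal disc, joined by four small necks, and $u$ is harmonic on most of it. Minimal discs of this kind go back to Smyth \cite{Sm}, and the picture is inspired by doubling constructions such as \cite{KY}; our proof, however, uses only a linear Neumann problem on a slit sphere. The two sheets must be held apart by a small source term. The key point is that this source has exactly the sign that can be absorbed by making $W$ more convex between the sheets.

In Section \ref{horns} each figure-eight is contracted to a point by curve shortening flow. We run the flow along a long cone with a rapidly slowing clock. Equation \eqref{EL} then becomes an elliptic regularization of the flow, in the spirit of \cite{Il}. Its error can be absorbed into $W$ except at the inflection points and the double points of the curves. We remove these two obstructions exactly, by bending the axis of the horn and by adjusting $W$ along it. The pieces are assembled in Section \ref{assembly}.

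\section{Some preliminaries}

Let $h$ be a smooth function on an open subset of $\Sp$, with variable $\omega$. Its \emph{gradient map} $X$ is the restriction to the sphere of the gradient of $|x|h(x/|x|)$. It satisfies $h=\omega\cdot X$ and $\omega\cdot dX=0$. Conversely, any map with $\omega\cdot dX=0$ is the gradient map of $\omega\cdot X$.

We call an $\R^3$-valued field on the sphere \emph{solenoidal} if its zero-homogeneous extension has no divergence. The divergence of $X$ is $\Delta h+2h$, where $\Delta$ is the spherical Laplacian, and that of $g(\omega)\omega$ is $2g$. Where $\Delta h+2h=0$, the components of $X$ are harmonic and $dX$ is symmetric and trace-free, so that $X$ is weakly conformal.

\begin{lemma}\label{divlemma}
Let $Y$ be an immersed surface in $\R^3$ with a nowhere vanishing normal field $N$. Suppose that $\II=(N\cdot\partial_{ij}Y)$ is non-degenerate, so that $\omega=N/|N|$ is a local coordinate. Let $G$ be a smooth function near the surface and $\eta$ a smooth function on it. Then $V=DG(Y)+\eta N$ is solenoidal if, and only if,
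\[
2\eta=\tr\big(\II^{-1}D^2G|_{\rm tan}\big),
\]
where $D^2G|_{\rm tan}$ is the restriction of $D^2G$ to the tangent plane.
\end{lemma}

\begin{proof}
We have $\partial_i\omega\cdot\partial_jY=-\II_{ij}/|N|$ and $\partial_iV\cdot\partial_jY=(D^2G|_{\rm tan}-\eta\,\II)_{ij}$. The divergence is the tangential trace of $dV\circ(d\omega)^{-1}$, which equals $-|N|\tr\big(\II^{-1}(D^2G|_{\rm tan}-\eta\,\II)\big)$.
\end{proof}

A \emph{jet} on a set $E\subset\R^d$ is a pair $(f,V)\colon E\to\R\times\R^d$. We write
\[
\mathcal B(p,p'):=f(p')-f(p)-V(p)\cdot(p'-p).
\]
The next lemma is a variant of the extension lemma in \cite[Section 4]{M1}.

\begin{lemma}[Convex extension]\label{ext}
Let $(f,V)$ be a continuous jet on a compact set $E$, let $Z\subset E$ be finite, and let $c>0$. Assume that
\begin{enumerate}
\item[(a)] $\mathcal B(p,p')\ge c|p-p'|^2$ for all $p,p'\in E$;
\item[(b)] near each $p\in E\setminus Z$ there is a smooth function $H$ with $(H,DH)=(f,V)$ on $E$ and $D^2H(p)>cI$.
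\end{enumerate}
Then $V=DW$ on $E$ for some uniformly convex $W\in C^1(\R^d)\cap C^\infty(\R^d\setminus Z)$ that is quadratic outside a compact set. Moreover, (b) follows from (a) at any point near which $E$ is a smooth embedded surface and the jet is smooth.
\end{lemma}

\begin{proof}
For the last assertion, note that (a) gives $df=V\cdot dp$ along the surface, so the jet has a smooth extension. By (a) again, its tangential Hessian is at least $2c$. It remains to add a large multiple of $\dist(\cdot,E)^2$.

Subtract from $(f,V)$ the jet of $c|p|^2/2$, and call the result $(f_0,V_0)$. Glue its local extensions by a partition of unity. They agree to first order on $E$, so on $E$ the Hessian of the glued function is a convex combination of theirs. We obtain an extension $H$ with $D^2H>0$ in a neighborhood of $E\setminus Z$ in $\R^d\setminus Z$, and we extend $(f_0,V_0)$ by $(H,DH)$.

Write $E\setminus Z=\bigcup_jK_j$ with $K_j$ compact. Set $E_0=E$ and $E_j=E_{j-1}\cup\{\dist(\cdot,K_j)\le r_j\}$. If $\mathcal B>0$ for distinct points of $E_{j-1}$, the same holds on $E_j$ for small $r_j$. Otherwise, as $r_j\to0$, offending pairs would accumulate at a single point of $K_j$, near which $H$ is strictly convex. We also require that $r_j\le1/j$, and that $(H,DH)$ oscillate by at most $1/j$ on balls of radius $r_j$ centered in $K_j$. Then $E_\infty=\bigcup_jE_j$ is compact, the jet is continuous on it, and $\mathcal B>0$ for distinct points. The function
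\[
W_0(p):=\frac c2|p|^2+\max_{p'\in E_\infty}\big\{f_0(p')+V_0(p')\cdot(p-p')\big\}
\]
is uniformly convex and smooth near $E\setminus Z$. For $p\in E$ the maximum is attained only at $p'=p$, so $W_0$ is differentiable at $p$ with gradient $V(p)$.

Take a smooth $r\ge0$ that vanishes exactly on $E$, is constant outside a ball, and has small $C^2$ norm. With a standard mollifier $\varrho$, put
\[
W_1(p):=\int_{B_1}W_0\big(p+r(p)y\big)\varrho(y)\,dy .
\]
For each $y$, the distributional Hessian of $p\mapsto W_0(p+r(p)y)$ is at least $c(1-|Dr|)^2-C|D^2r|\ge c/2$, as one sees by smoothing $W_0$. Thus $W_1$ is uniformly convex. It is smooth where $r>0$ and near $E\setminus Z$, and $W_1-W_0=O(\dist(\cdot,E)^2)$ near $E$. Hence $W_1$ is differentiable everywhere, so of class $C^1$, and $DW_1=V$ on $E$. Finally, let $W$ be a regularized maximum of $W_1$ and $c|p|^2-C$, with $C$ large.
\end{proof}

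\section{Shrinking figure-eights}

Throughout, $\tau$ denotes arclength on a plane curve.

\begin{definition}
A smooth immersion $\gamma=(\gamma_1,\gamma_2)\colon\R/2\pi\mathbb Z\to\R^2$ is \emph{admissible} if
\begin{enumerate}
\item $\gamma(\theta+\pi)=(-\gamma_1(\theta),\gamma_2(\theta))$;
\item its only self-intersection is one transversal double point;
\item it has a unit normal $\nu=(\cos\phi,\sin\phi)$, where $|\phi|<\pi$, $\phi(\theta+\pi)=-\phi(\theta)$, and $\phi$ has exactly two critical points, both non-degenerate.
\end{enumerate}
\end{definition}

These conditions persist under small smooth perturbations that respect (1). We call a function of $\theta$ \emph{even} or \emph{odd} according to its behavior under $\theta\mapsto\theta+\pi$. The curvature $\kappa=\gamma_{\tau\tau}\cdot\nu$ is odd and has exactly two zeros. They are simple, and $\nu_2\neq0$ at both. The function $\gamma_1$ is odd as well, and by (1) and (2) it also has exactly two zeros, both simple.

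\begin{lemma}\label{flow}
Let $\gamma_t=\gamma_{\tau\tau}$ on the maximal interval $[0,T)$, with an admissible initial curve. Then the curves remain admissible and in the convex hull of the initial one, $\max|\phi|$ does not increase, and the curves converge to a point as $t\to T$.
\end{lemma}

The last assertion is a case of a conjecture of Grayson \cite{Gr}. It was proved under a different symmetry in \cite{DHW}, and a proof in general appears in the recent preprint \cite{NH}. We include a short argument for our case.

\begin{proof}
The symmetry persists by uniqueness. The statements on the convex hull and on $\phi$, which solves $\phi_t=\phi_{\tau\tau}$, follow from the maximum principle. By \cite{A1,A2}, the number of zeros of $\kappa$ and the number of self-intersections do not increase, and they drop when a multiple zero or a self-tangency occurs. By symmetry these numbers are at least two and one, respectively. Hence the curves remain admissible.

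We use two more known facts. For a figure-eight whose loops have equal areas, these areas tend to zero as $t\to T$; see \cite{Gr} and \cite[Lemma 4]{DHW}. Also, a bounded solution of the graphical flow on $I\times[0,T)$, with $I$ an open interval, extends smoothly to $I\times(0,T]$; see \cite{EH}.

Since $\phi$ has only two zeros, the curve is the union of two graphs $z_2=w(t,\pm z_1)$, $|z_1|\le r(t)$, with $r$ decreasing. Suppose $r(T)>0$. On $(0,r(T))$ the difference $w(t,z_1)-w(t,-z_1)$ has a fixed sign and solves a linear parabolic equation. By the strong maximum principle it does not vanish at time $T$, which contradicts the decay of the areas. Thus $r(T)=0$.

The right loop is a simple closed curve with one corner, so its normal turns by more than $\pi$. The values of $\phi$ at its two ends are opposite. Hence it contains in its interior an arc along which $\phi$ runs monotonically through $[-\pi/2,\pi/2]$. This arc is a graph $z_1=\widetilde w(t,z_2)>0$. Its endpoints and their mirror images are all the critical points of $\gamma_2$, so it spans the full height of the curve. If this height did not tend to zero, the strong maximum principle would give $\widetilde w(T,\cdot)>0$ on an interval, contrary to $r(T)=0$.
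\end{proof}

\section{The central body}\label{body}

Consider the isometries
\[
R(x_1,x_2,x_3)=(-x_2,x_1,x_3),\qquad J(x_1,x_2,x_3)=(-x_1,x_2,-x_3).
\]
We call $h$ \emph{symmetric} if $h\circ R=h\circ J=-h$. Its gradient map then satisfies $X\circ R=-RX$ and $X\circ J=-JX$. The maps $-R$ and $-J$ permute the four vectors
\[
n_1=\tfrac1{\sqrt3}(-\sqrt2,0,1),\qquad n_{i+1}=-Rn_i ,
\]
and $n_i\cdot n_j=-1/3$ for $i\ne j$. Thus $\mathcal T=\{p: n_i\cdot p\le1\mbox{ for all }i\}$ is a regular tetrahedron.

Let $e=\frac1{\sqrt3}(1,0,\sqrt2)$. We identify $n_1^\perp$ with $\R^2$ through the basis $(e_2,e)$, and we write $\arc(\phi)=\cos\phi\,e_2+\sin\phi\,e$. For small $\epsilon\ge0$ put
\[
\Theta=\frac{2\pi}3-\epsilon,\qquad\Gamma_1=\arc([-\Theta,\Theta]),\qquad\Gamma_{i+1}=R\Gamma_i,\qquad\Omega_\epsilon=\Sp\setminus\bigcup_{i=1}^4\Gamma_i .
\]
The great circles through $\Gamma_1$ and $\Gamma_3$ meet at $\pm e_2$. Those through $\Gamma_1$ and $\Gamma_2$ meet at $\pm q$, where
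\[
q=\tfrac12(1,1,\sqrt2)=\arc(\tfrac\pi3)=R\arc(\tfrac{2\pi}3),\qquad-q=\arc(-\tfrac{2\pi}3)=R\arc(-\tfrac\pi3).
\]
Hence the four slits are disjoint for $\epsilon>0$. Adding both sides of each slit to $\Omega_\epsilon$ gives a compact Riemann surface $M$ with four boundary circles $\partial_iM$. At the tip of a slit, the local coordinate is the square root of a stereographic one.

For $\epsilon=0$ the slits touch at the eight \emph{junctions} $\pm R^jq$, and $\Omega_0$ has six components. These are the squares $\pm Q$ and the four lunes $R^jL$, where
\[
Q=\big\{\sqrt2\max(|\omega_1|,|\omega_2|)<\omega_3\big\},\qquad L=\{\omega\cdot n_1>0,\ \omega\cdot n_2>0\}.
\]
The angles of $Q$ equal $\vartheta=\arccos(-1/3)\in(\pi/2,\pi)$, and those of $L$ equal $\pi-\vartheta$. One side of $Q$ is $\arc([\pi/3,2\pi/3])$. For $\epsilon>0$, the sets $Q$ and $L$ communicate through a gap of length $\epsilon$ next to $q$.

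\begin{proposition}[Central body]\label{core}
For small $\epsilon>0$ there are a symmetric function $h$ on $\Omega_\epsilon$, whose gradient map $X$ extends smoothly to $M$, a smooth solenoidal field $V$ with $V\circ R=-RV$, and a compact set $\mathcal P=-\mathcal P\subset\Omega_\epsilon$, such that the following hold.
\begin{enumerate}
\item[(i)] $X(M)\subset\mathcal T$, and $n_i\cdot X=1$ exactly on $\partial_iM$.
\item[(ii)] Outside $\mathcal P$ we have $V=X$. At each point of $\mathcal P$ we have $|X|,|V|\le1/10$, the map $X$ is an immersion, and its value is taken nowhere else in $M$. The jet $(|X|^2/2,V)$ on $X(M)$ satisfies $\mathcal B(p,p')\ge\frac14|p-p'|^2$.
\item[(iii)] A collar of $\partial_1M$ has coordinates $(s,\theta)$, with $-\sqrt{2t_0}\le s\le0$, in which
\[
X=(1+s)n_1+\gm(-s^2/2,\theta).
\]
Here $\gm(t,\cdot)$, $|t|\le t_0$, is a smooth family of admissible curves in $n_1^\perp$. At $t=0$ it satisfies $\gm_t=\gm_{\tau\tau}$ and $\nu=\omega$.
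\item[(iv)] The function $h(\omega)+h(-\omega)$ takes both signs on $\mathcal P$.
\end{enumerate}
\end{proposition}

\begin{proof}
We look for $h$ among the symmetric $H^1$ solutions of the Neumann problem
\begin{equation}\label{neumann}
-\Delta h-2h=\lambda_1\zeta\ \mbox{ in }\Omega_\epsilon,\qquad n_i\cdot\nabla h=\lambda_0\ \mbox{ on both sides of }\Gamma_i ,
\end{equation}
where $\lambda_0\ge0$, and $\zeta$ is a smooth function with compact support $\mathcal P\subset\Omega_0$, chosen below.

\medskip
\noindent{\bf Step 1 -} \emph{Two maximum principles.}
On $\Gamma_i$ we have $n_i\cdot X=\lambda_0$. Since $dX$ is symmetric, the outer normal derivative $\dn X$ is parallel to $n_i$ there. The orthogonal projection of $\mathcal T$ onto the plane of a face is that face. Hence, on $\Gamma_i$, the point of $\lambda_0\mathcal T$ nearest to $X$ lies in the plane $\{n_i\cdot p=\lambda_0\}$. It follows that
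\begin{equation}\label{mp1}
\dist(X,\lambda_0\mathcal T)^2\mbox{ is subharmonic off }\mathcal P\mbox{ and has zero Neumann data.}
\end{equation}
If $\lambda_0=1$ and $X$ takes values in $\mathcal T$, then $\dn X$ is a non-negative multiple of $n_i$. In that case Hopf's lemma gives:
\begin{equation}\label{mp2}
\begin{gathered}
\mbox{if }\xi\cdot n_i\ge0,\mbox{ then }\xi\cdot X\mbox{ has no local minimum on }\Gamma_i,\\
\mbox{unless it is locally constant.}
\end{gathered}
\end{equation}

\medskip
\noindent{\bf Step 2 -} \emph{The problem for $\epsilon=0$.}
We claim that the homogeneous problem has no symmetric solution other than zero. By separation of variables, the Neumann eigenfunctions of $L$ with eigenvalue $2$ are the multiples of $\omega\cdot q$. The map $RJ$ preserves $L$ and all symmetric functions, but it sends $q$ to $-q$. This settles the claim on the lunes.

On $Q$, a symmetric function is the sum of one that is odd in $\omega_1$ and in $\omega_2$, and one that is odd across both diagonals. So it suffices to consider
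\[
Q^+:=Q\cap\{\omega_1>0,\ \omega_2>0\}\quad\mbox{and}\quad Q\cap\{\omega_1>|\omega_2|\},
\]
with Neumann conditions on $\partial Q$ and Dirichlet conditions on the rest of the boundary. In both domains $\omega_1$ is a positive solution, with $\dn\omega_1\ge0$ and $\dn\omega_1\not\equiv0$ on the Neumann part. Hence their first eigenvalues exceed $2$. The claim follows, and the maximum principle holds in $Q^+$.

Let $h_0$ be the solution for $(\lambda_0,\lambda_1)=(1,0)$, with gradient map $X_0$. On $L$ we have $X_0\equiv P$, where
\[
P=\tfrac32(n_1+n_2)=\sqrt{3/2}\,(-1,1,0)\in\mathcal T .
\]
By uniqueness, $h_0|_Q$ is even in $\omega_1$ and in $\omega_2$, and odd across the diagonals. In particular $X_0(e_3)=0$, and $X_0(-\omega)=X_0(\omega)$ on $Q$. Near $q$, the function $h_0-P\cdot\omega$ has zero Neumann data and is odd across the diagonal. As $\vartheta<\pi$, separation of variables shows that $X_0$ is continuous on $\overline Q$, with $X_0(q)=P$ and $h_0(q)=0$. By \eqref{mp1}, $X_0(\overline Q)\subset\mathcal T$.

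The function $e_2\cdot X_0$ vanishes on $Q\cap\{\omega_2=0\}$ and is positive at the two corners with $\omega_2>0$. Moreover $e_2\cdot n_i\ge0$ for $i=1,2,3$. By \eqref{mp2}, it is positive on $\overline Q\cap\{\omega_2>0\}$, and by Hopf's lemma its differential at $e_3$ is not zero. By symmetry and conformality, $e_3$ is the only zero of $X_0$ in $\overline Q$, and $X_0$ is an immersion there.

Fix a closed cap $\mathcal C\subset Q$ centered at $e_3$ on which $X_0$ is an embedding, and $0<r_0<1/10$ with $|X_0|>2r_0$ on $\overline Q\setminus\mathcal C$. Take a closed disc $\mathcal P_1\subset Q^+$, centered on the diagonal, on which $|X_0|<r_0/2$. Let $\zeta$ be a non-negative radial bump with support $\mathcal P_1$. Extend it to be odd in $\omega_1$ and in $\omega_2$, and even under $\omega\mapsto-\omega$. Then $\zeta$ is symmetric, and its support $\mathcal P$ consists of eight disjoint discs.

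Let $k_0$ be the solution for $(\lambda_0,\lambda_1)=(0,1)$. It vanishes on the lunes. On $Q$ it is odd in $\omega_1$ and in $\omega_2$, and it is positive on $Q^+$ up to the Neumann sides. It is continuous at $q$, and its mean on the arc of $Q$ at distance $r$ from $q$ is $k_0(q)\cos r$. Hence $k_0(q)>0$.

\medskip
\noindent{\bf Step 3 -} \emph{Opening the gaps.}
Let $\mathcal H_\epsilon$ be the space of symmetric functions in $H^1(\Omega_\epsilon)$. As $\epsilon\downarrow0$, these form an increasing family of closed subspaces of $\mathcal H_0$. Their union is dense, because the junctions have zero capacity. The boundary term in the weak form of \eqref{neumann} involves only the jumps of the test function across the slits. So the weak problem on $\mathcal H_\epsilon$ is the restriction of the one on $\mathcal H_0$. The latter is given by an invertible operator $I-\mathcal K$ with $\mathcal K$ compact, and the projections of $\mathcal K$ onto $\mathcal H_\epsilon$ converge to $\mathcal K$ in norm. Thus, for small $\epsilon$, there are solutions $h_\epsilon$ and $k_\epsilon$ for the data $(1,0)$ and $(0,1)$. They converge to $h_0$ and $k_0$ in $H^1(\Omega_0)$, and smoothly up to the slits away from the junctions.

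In polar coordinates $(r,\theta)$ about a tip of $\Gamma_i$, with $0<\theta<2\pi$, a solution has the form
\[
h=\lambda_0\,n_i\cdot\omega+\sum_{j\ge0}a_j\tan^{j/2}(r/2)\,(j/2+\cos r)\cos(j\theta/2).
\]
Its gradient is bounded if $a_1=0$. The symmetries permute the eight tips transitively, so this is a single linear condition. Choose a unit vector $(\lambda_0,\lambda_1)$, with $\lambda_0\ge0$, such that $h=\lambda_0h_\epsilon+\lambda_1k_\epsilon$ satisfies it. By Schwarz reflection and the removability of points for bounded harmonic functions, $X$ is analytic up to $\partial M$, tips included. In particular, \eqref{mp1} and \eqref{mp2} hold on all of $\partial M$.

By \eqref{mp1}, the function $\dist(X,\lambda_0\mathcal T)$ attains its maximum on $\mathcal P$. So $X$ is bounded independently of $\epsilon$. Integrating along paths through the gap, we see that any limit $\bar\lambda_0h_0+\bar\lambda_1k_0$ of the functions $h$ takes the same value at $q$ from $Q$ and from $L$. This means $\bar\lambda_1k_0(q)=0$. Therefore $\lambda_1\to0$, and we may normalize so that
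\[
h=h_\epsilon+\lambda k_\epsilon,\qquad\lambda\to0\ \mbox{ as }\epsilon\to0 .
\]

Now $X(\mathcal P)\subset B_{r_0/2}\subset\mathcal T$, hence $X(M)\subset\mathcal T$. The strong maximum principle on the connected set $M\setminus\mathcal P$, together with \eqref{mp2} for $\xi=-n_i$ on the other three slits, proves (i). Hopf's lemma gives
\begin{equation}\label{hopf}
\dn(n_i\cdot X)>0\quad\mbox{on }\partial_iM .
\end{equation}
We also have, for small $\epsilon$,
\begin{equation}\label{preimage}
|X|>r_0\quad\mbox{outside }\mathcal C\cup(-\mathcal C).
\end{equation}
Away from the junctions this follows from $X\to X_0$. Consider a small fixed disc about $q$. On its half $\{\omega\cdot n_1<0\}$, whose diameter lies in $\Gamma_1$, the convergence is still smooth. On the other half, \eqref{mp2} shows that $(n_1+n_2)\cdot X$ attains its minimum on the circular boundary, where it is close to $2$. This proves \eqref{preimage}.

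\medskip
\noindent{\bf Step 4 -} \emph{Separation of the two sheets.}
Put $\psi(\omega)=h(\omega)+h(-\omega)$ on $Q$. This function is odd in $\omega_1$ and in $\omega_2$, and even across the diagonals. It solves $-\Delta\psi-2\psi=2\lambda\zeta$, and its gradient map is $X(\omega)-X(-\omega)$. On the side $\omega=\arc(\phi)$, $\pi/3<\phi<\pi/2$, of $Q^+$ we have
\[
\dn\psi=-m,\qquad m:=1-n_1\cdot X(-\omega).
\]
By (i), $m>0$ for $\phi<\pi/3+\epsilon=\pi-\Theta$, and $m=0$ otherwise. The other side through $q$ is the mirror image of this one. Thus
\[
\psi=2\lambda k_0-\psi_1\quad\mbox{in }Q^+,
\]
where $\psi_1>0$ solves $\Delta\psi_1+2\psi_1=0$, with Neumann data $m$ and zero Dirichlet data.

Let $h^+(\phi)$ be the trace of $h$ at $\arc(\phi)$ from the side $\omega\cdot n_1>0$. Since $dX$ is trace-free, \eqref{hopf} gives
\begin{equation}\label{convexarc}
(h^+)''+h^+>0\quad\mbox{on }(-\Theta,\Theta).
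\end{equation}
The antipode of $q_\epsilon:=\arc(\pi-\Theta)$ is the tip $\arc(-\Theta)$. Therefore
\[
\psi(q_\epsilon)=h^+(\pi-\Theta)+h^+(-\Theta)=\int_{-\Theta}^{\pi-\Theta}\big((h^+)''+h^+\big)\sin(\phi+\Theta)\,d\phi>0 .
\]
In other words,
\begin{equation}\label{sign}
2\lambda>\frac{\psi_1(q_\epsilon)}{k_0(q_\epsilon)}>0 .
\end{equation}

To estimate $\psi_1$, let $\xi$ be the power $\pi/\vartheta$ of a stereographic coordinate at $q$. It maps the corner of $Q$ onto a half-disc, sends $q_\epsilon$ to some $\xi_\epsilon>0$, and turns $m$ into a measure on $[-\xi_\epsilon,\xi_\epsilon]$. Denote its mass by $\bar m$. The conformal factor is comparable to $|\xi|^{2\vartheta/\pi-2}$, which lies in $L^p$ for some $p>2$ because $\vartheta>\pi/2$. So $k_0$ is $C^1$ in the variable $\xi$. Set
\[
\mathcal N(\xi)=\frac1\pi\int\log\frac1{|\xi-y|}\,dm(y).
\]
The difference between $\psi_1$ and a fixed radial cut-off of $\mathcal N$ has zero boundary data. It solves an equation whose right-hand side is $O(\bar m)$ in $L^p(d\xi)$, for some $p>2$. By Step 2 and $W^{2,p}$ estimates, $\psi_1-\mathcal N=O(\bar m)$ in the $C^1$ norm of the variable $\xi$ near $q$, and $\psi_1=O(\bar m)$ in $C^1$ away from $q$.

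This has two consequences. First, $\psi_1(q_\epsilon)/\bar m\to\infty$, so \eqref{sign} gives $\bar m=o(\lambda)$ and
\begin{equation}\label{psi}
\psi=2\lambda k_0+o(\lambda)\quad\mbox{in }C^1\mbox{ on compact subsets of }\overline{Q^+}\setminus\{q\}.
\end{equation}
This proves (iv). Second, there is $\xi_0>0$, independent of $\epsilon$, such that for real $\xi\in(\xi_\epsilon,\xi_0]$,
\[
k_0\frac{d}{d\xi}\Big(\frac{\psi_1}{k_0}\Big)\le\frac1\pi\int\Big(-\frac1{\xi-y}+C\log\frac1{\xi-y}+C\Big)dm(y)<0 .
\]
With \eqref{sign}, this gives $\psi>0$ on $[\xi_\epsilon,\xi_0]$. On the rest of the side we use \eqref{psi}, and the fact that $k_0(\arc(\phi))$ has negative derivative at $\pi/2$, by reflection and Hopf's lemma. By symmetry, $\psi(\arc(\phi))=h^+(\phi)-h^+(\pi-\phi)$ for $\pi-\Theta\le\phi\le\pi/2$. We conclude that
\begin{equation}\label{ordered}
h^+(\phi)>h^+(\pi-\phi)\ \mbox{ for }\pi-\Theta\le\phi<\frac\pi2,\qquad(h^+)'\Big(\frac\pi2\Big)<0 .
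\end{equation}

\medskip
\noindent{\bf Step 5 -} \emph{Absorbing the source.}
Define $V=X+\frac\lambda2\zeta\,\omega$. By \eqref{neumann}, $V$ is solenoidal. For $p=X(\omega)$ and $p'=X(\omega')$,
\[
\mathcal B(p,p')=\frac12|p'-p|^2-\frac\lambda2\zeta(\omega)\,\omega\cdot(p'-p).
\]
By symmetry we need only consider $\omega\in\mathcal P_1$, where $\lambda\zeta\ge0$. We claim that
\begin{equation}\label{onesided}
\omega\cdot(p'-p)\le C|p'-p|^2,
\end{equation}
with $C$ independent of $\epsilon$. For $\omega'\notin\pm\mathcal C$ this follows from \eqref{preimage}. For $\omega'\in\mathcal C$ it holds because $X|_{\mathcal C}$ converges smoothly to an embedding and has normal $\omega$ at $p$. For $\omega'\in-\mathcal C$, put $p''=X(-\omega)$. For the same reason, $\omega\cdot(p'-p'')\le C|p'-p''|^2$. By \eqref{psi}, $\omega\cdot(p''-p)=-\psi(\omega)\le-c\lambda$ and $|p''-p|\le C\lambda$. Hence
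\[
\omega\cdot(p'-p)\le-\frac c2\lambda+C|p'-p|^2 .
\]
This proves \eqref{onesided}, and the three cases show that $p'\ne p$ unless $\omega'=\omega$. Since $\lambda\to0$, we obtain (ii).

\medskip
\noindent{\bf Step 6 -} \emph{The boundary curves.}
By \eqref{hopf}, the harmonic function $s=n_1\cdot X-1$ and a multiple $\theta$ of its conjugate, of period $2\pi$, are coordinates near $\partial_1M$. The holomorphic involution $J$ preserves $s$, so it acts by $\theta\mapsto\theta+\pi$. The projection of $X$ onto $n_1^\perp$ is analytic and even in $s$. It therefore equals $\gm(-s^2/2,\theta)$, with $\gm$ analytic near $t=0$. On $s=0$ we have $X_s=n_1$. Conformality then shows that $|\gm_\theta|$ is a positive constant there, and harmonicity gives $\gm_t=-X_{ss}=\gm_{\tau\tau}$.

It remains to check that $\gm(0,\cdot)$ is admissible. Property (1) follows from $X\circ J=-JX$. The normal is $\omega=\arc(\phi)$, and $\phi$ has on $\partial_1M$ two non-degenerate critical points, the tips. This gives (3).

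To prove (2), note that the curve consists of the arc $\gamma^+=h^+\arc+(h^+)'\arc'$, $|\phi|\le\Theta$, and its mirror image. By \eqref{convexarc}, $(\gamma^+)'$ is a positive multiple of $(-\sin\phi,\cos\phi)$. Let $r=\gamma_1^+(0)$ and $z_*=\gamma^+_1(-\Theta)=-\gamma_1^+(\Theta)$. Then $z_*>0$, since $\gamma_1^+(7\pi/12)$ tends to $e_2\cdot X_0(\arc(7\pi/12))<0$. So the curve is the union of the graphs $z_2=w(\pm z_1)$ over $[-r,r]$. Here $w$ is strictly concave on $[-z_*,r]$, where its graph is $\gamma^+([0,\Theta])$, and convex on $[-r,-z_*]$.

The top of the concave part has abscissa $-(h^+)'(\pi/2)>0$, so $w'(0)>0$. Thus the graphs cross transversally at $z_1=0$, and $w(z)-w(-z)$ is positive near both ends of $(0,r)$. Suppose it has a non-positive minimum at some $z\in(0,r)$. It is strictly concave on $[z_*,r]$, so $z\le z_*$. Also $w'(z)=-w'(-z)$. Hence $(z,w(z))=\gamma^+(\phi)$ and $(-z,w(-z))=\gamma^+(\pi-\phi)$ for some $\phi\in[\pi-\Theta,\pi/2)$. But then
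\[
h^+(\phi)-h^+(\pi-\phi)=\big(w(z)-w(-z)\big)\sin\phi\le0,
\]
contrary to \eqref{ordered}. This proves (2), and (iii) follows for small $t_0$.
\end{proof}

From now on the central body is fixed. We take $t_0\le1/2$ so small that the four collars are disjoint from each other and from $\mathcal P$.

\section{Attaching the horns}\label{horns}

Let $\gc(t,\cdot)$, $0\le t<T$, be the curve shortening flow of $\gm(0,\cdot)$. By Lemma \ref{flow}, the curves $n_1+\gc$ shrink to a point $p_0$ of the first face of $\mathcal T$, lying on their axis of symmetry. We use the coordinates
\[
p=p_0+sn_1+y,\qquad y\in n_1^\perp=\R^2,
\]
and translate $\gm$ and $\gc$ accordingly, so that $\gc\to0$ as $t\to T$.

The construction depends on one small parameter $\ell>0$. The symbol $o(1)$ denotes a quantity that tends to zero uniformly as $\ell\to0$. Let $\chi(t)=\chi_0(t/\ell)$, where $\chi_0$ is a fixed smooth non-decreasing function, equal to $0$ near $(-\infty,0]$ and to $1$ on $[1,\infty)$. Put
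\[
\gamma=(1-\chi)\gm+\chi\gc,\qquad-t_0\le t<T .
\]
These curves are admissible. Let $v=\gamma_t\cdot\nu$, and let $v_t$ denote the derivative of $v$ along normal trajectories. The two families agree to first order at $t=0$. Hence, for $|t|\le\ell$, the functions $\gamma_t$, $\gamma_{tt}$ and $(v-\kappa)/\ell$ are bounded independently of $\ell$, together with all their $\theta$-derivatives. For $t\ge\ell$ we have $v=\kappa$.

We write $K(t)$ for positive continuous functions on $[-t_0,T)$ that depend only on $\gm$, $\gc$ and $\chi_0$, and may change from line to line. A quantity bounded by such a function is called \emph{controlled}. Only countably many functions $K$ occur. So we can fix a smooth decreasing $\mu_0>0$, tending to zero with all its derivatives as $t\to T$, such that $K\sqrt{\mu_0}\to0$ for each of them. Let $\mu$ be smooth and decreasing, with
\[
\mu=-2t\ \mbox{ for }t\le-\ell,\qquad\mu=\ell\mu_0/\mu_0(\ell)\ \mbox{ for }t\ge\ell .
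\]
Then $\ell\le\mu\le2\ell$ for $|t|\le\ell$, and
\begin{equation}\label{small}
K\sqrt\mu=o(1)\ \mbox{ on }[-\ell,T),\qquad K\sqrt\mu\to0\ \mbox{ as }t\to T .
\end{equation}

Set $\delta=\ell^2$, and define $\rho$, $a$ and $s$ as functions of $t$ by
\[
\rho_t=-\frac\rho\mu+\delta\chi,\qquad a_t=-\frac{\delta\chi a}{\rho},\qquad s_t=\frac a\rho ,
\]
with $\rho=-s=\sqrt{-2t}$ and $a=1$ for $t\le-\ell$. We also regard $t$ as a function of $s$, and denote $d/ds$ by a prime. With $\Pi=\rho^2/a$ and $\alpha=\delta\chi_t/\rho$, we have
\begin{equation}\label{identities}
a'=-\delta\chi,\quad at'=\rho,\quad a(t')^2=\Pi,\quad a''=-\Pi\alpha,\quad2a't'+at''=-\Pi/\mu .
\end{equation}

\begin{lemma}\label{profile}
For small $\ell$ we have $0\le\alpha\le1$, and
\[
\delta\mu\le\rho\le3\sqrt\mu\ \mbox{ on }[-\ell,T),\qquad\int_{-\ell}^T\frac\rho\mu\,dt=o(1).
\]
For fixed $\ell$ and every $j$, we have $a=O(\mu^j)$ as $t\to T$. The function $s$ increases to a finite limit $s_*=(1+o(1))/\delta$.
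\end{lemma}

\begin{proof}
For $|t|\le\ell$ we have $c\sqrt\ell\le\rho\le2\sqrt\ell$, so $\alpha=O(\sqrt\ell)$. For $t\ge\ell$, the ratio $r=\rho/\mu$ solves $\mu r_t=\delta-(1+\mu_t)r$, and $-1/2\le\mu_t\le0$. Hence $\delta\le\rho/\mu\le2/\sqrt\ell$ on $[-\ell,T)$, which gives the bounds for $\rho$. Integrating the equation for $\rho$ bounds the integral by $\sqrt{2\ell}+\delta T$. Finally, for $t\ge\ell$,
\[
\big(\log(a\mu^{-j})\big)_t\le-\big(\delta\sqrt\ell/2+j\mu_t\big)/\mu ,
\]
and this is negative near $T$. So $a\to0$ at the stated rate. The value of $s_*$ follows from $a'=-\delta\chi$.
\end{proof}

Let $\beta_1(t)$ and $\beta_2(t)$ be smooth functions, to be chosen, that vanish for $t\le-\ell$. Define $b(s)$ and $\Phi(s)$ by
\[
b''=\Pi\beta_1,\qquad\Phi''=\Pi\,(1/\mu+\beta_2),
\]
with $b=0$ and $\Phi=s^2/2$ for $t\le-\ell$. We use $t$ and $z=(y-be)/a$ as curvilinear coordinates; recall that $e=(0,1)$ in $n_1^\perp$. Our surface $\Sigma_1$ and our approximate integrand are
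\begin{align*}
Y(t,\theta)&=p_0+sn_1+a\gamma(t,\theta)+be,\qquad-t_0\le t<T,\\
G(p)&=\frac a2|z|^2+\Phi(s)+p_0\cdot p-\frac12|p_0|^2 .
\end{align*}
For $t\le-\ell$, the surface is part of the collar of the central body, and $G=|p|^2/2$. We call the part $t\ge-\ell$ the \emph{horn}. A normal field is
\begin{equation}\label{normal}
N=\nu-\big(a'\gamma\cdot\nu+\rho v+b'\nu_2\big)n_1 .
\end{equation}
By Proposition \ref{core}(iii), $N/|N|$ is the spherical variable $\omega$ for $t\le-\ell$.

\begin{proposition}[Solving the equation]\label{solve}
For small $\ell$, one can choose controlled $\beta_1,\beta_2$ and a smooth even function $\eta(t,\theta)$, vanishing for $t\le-\ell$, with the following properties. The map $N/|N|$ is a local diffeomorphism, $|\eta|\le K\sqrt\mu$, and
\[
V:=DG(Y)+\eta\gamma_1N
\]
is solenoidal.
\end{proposition}

\begin{proof}
Along a straight line, $s$ and $y=az+be$ are affine functions of the parameter. Therefore $a\ddot z+2a'\dot s\dot z=-(a''z+b''e)\dot s^2$. Inserting this and \eqref{identities} into the second derivative of $a\,g(t,z)$, we find, for any smooth $g$,
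\begin{equation}\label{hess}
D^2(ag)=a\Big\{D^2_{t,z}g-\Big[\frac{g_t}\mu+\alpha(g-z\cdot D_zg)+\beta_1g_{z_2}\Big]dt^2\Big\}.
\end{equation}
Here the Euclidean Hessian on the left is written as a quadratic form in $(dt,dz)$. In particular,
\begin{equation}\label{hessG}
D^2G=a\big\{|dz|^2+\Lambda\,dt^2\big\},\qquad\Lambda:=\frac1\mu+\beta_2+\frac\alpha2|z|^2-\beta_1z_2 .
\end{equation}

We compute on $\Sigma_1$ in the frame given by $\partial_t$, taken along normal trajectories, and $\partial_\tau$. By \eqref{identities} and \eqref{hessG},
\[
\II=a\begin{pmatrix}-v/\mu+v_t-\alpha\gamma\cdot\nu+\beta_1\nu_2&v_\tau\\ v_\tau&\kappa\end{pmatrix},\qquad
D^2G|_{\rm tan}=a\begin{pmatrix}\Lambda+v^2&0\\0&1\end{pmatrix}.
\]
Put $\mathcal D=-a^{-2}\det\II$. Where $\mathcal D\ne0$, we have $\tr(\II^{-1}D^2G|_{\rm tan})=-\mathcal E/\mathcal D$, with
\begin{align*}
\mathcal E&=a^{-1}\II_{tt}+\kappa(\Lambda+v^2)=\mathcal E_0+\beta_1(\nu_2-\gamma_2\kappa)+\beta_2\kappa,\\
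\mathcal E_0&=\frac{\kappa-v}\mu+v_t+\kappa v^2+\alpha\Big(\frac\kappa2|\gamma|^2-\gamma\cdot\nu\Big).
\end{align*}
The function $\mathcal E_0$ does not involve $\beta_1$ or $\beta_2$. It is odd, and it is controlled together with its $\theta$-derivatives. For $t\le-\ell$ the normal is a coordinate and $DG(Y)=X$ is solenoidal. So $\mathcal D\neq0$ and $\mathcal E_0=0$ there, by Lemma \ref{divlemma}.

Let $\beta_1(t)$ be the common value of $-\mathcal E_0/\nu_2$ at the two zeros of $\kappa$. Then $\big(\mathcal E_0+\beta_1(\nu_2-\gamma_2\kappa)\big)/\kappa$ is smooth and even. Let $-\beta_2(t)$ be its common value at the two zeros of $\gamma_1$. We obtain
\[
\mathcal E=\gamma_1\kappa\,\mathcal E_1 ,
\]
whether or not the zeros of $\kappa$ and $\gamma_1$ coincide. Here $\mathcal E_1$ is odd, and $\beta_1$, $\beta_2$, $\mathcal E_1$ are smooth and controlled.

For $t\ge-\ell$ we have $\kappa^2+v_\tau^2\ge1/K$, because the zeros of $\kappa$ are simple. So, by \eqref{small},
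\begin{equation}\label{saddle}
\mathcal D=\kappa^2\big(\Lambda+v^2-\gamma_1\mathcal E_1\big)+v_\tau^2\ge\frac{\kappa^2}{4\mu}+\frac1K .
\end{equation}
Take $\eta=-\kappa\mathcal E_1/(2\mathcal D)$. Then $|\eta|\le K\sqrt\mu$ by \eqref{saddle}, and Lemma \ref{divlemma} shows that $V$ is solenoidal.
\end{proof}

We endow $\Sigma_1$ with the jet $(f,V)$, where $f=G$. It is single-valued, since $\gamma_1=0$ at the double points. We have $(b')_t=\rho\beta_1$ and $(\Phi')_t=\rho(1/\mu+\beta_2)$. By \eqref{small} and Lemma \ref{profile}, the functions $b'$ and $\Phi'$ are $o(1)$ on $[-\ell,T)$ and converge as $t\to T$. Also
\begin{equation}\label{gradG}
DG=p_0+z+\big(\Phi'-\tfrac12a'|z|^2-b'z_2\big)n_1 .
\end{equation}
Thus, as $t\to T$, the surface converges to a point
\begin{equation}\label{tip}
p_1^*=s_*\big(n_1+o(1)\big),
\end{equation}
and the jet extends continuously to it.

To a point $p=Y(t,\theta)$ of the horn we associate its \emph{foot} $\bar p=p_0+\gamma(t,\theta)$, which lies in the first face of $\mathcal T$, and its \emph{height} $s(p)=\max\{s,0\}$. Since $a'$ and $b'$ are $o(1)$, and by \eqref{gradG},
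\begin{equation}\label{foot}
p=\bar p+s(p)n_1+o(1)\big(1+s(p)\big),\qquad V(p)=\bar p+o(1).
\end{equation}

\begin{proposition}[Convexity along a horn]\label{hornconvex}
For small $\ell$ there is $c_\ell>0$ such that $\mathcal B(p,p')\ge c_\ell|p-p'|^2$ on $\Sigma_1$. Near each double point the jet has a smooth extension whose Hessian at that point is at least $2c_\ell I$. Moreover, for $p$ on the horn and all $p'\in\R^3$,
\begin{align}
f(p)&\ge\tfrac12|\bar p|^2+s(p)-o(1)\big(1+s(p)\big),\label{lower}\\
f(p)+V(p)\cdot(p'-p)&\le\bar p\cdot p'-\tfrac12|\bar p|^2+o(1)(1+|p'|).\label{upper}
\end{align}
\end{proposition}

\begin{proof}
\noindent{\bf Step 1 -} Fix $K_0>1+\sup|\gamma|$, independent of $\ell$, and let
\[
U=\{-t_0\le t<T,\ |z|\le K_0+t\}\supset\Sigma_1 .
\]
By \eqref{identities} and \eqref{small}, $\big(a(K_0+t)\big)''\le-\Pi/\mu\le-|b''|$. Within the slab $-t_0\le t<T$, the set $U$ is defined by the inequalities $\xi\cdot y\le b\,\xi\cdot e+a(K_0+t)$, for unit vectors $\xi$. Their right-hand sides are concave in $s$, so $U$ is convex.

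On $U$ we have $1/(2\mu)\le\Lambda\le2/\mu$. Recall that $a\,dt=\rho\,ds$ and $a\,dz=dy-(a'z+b'e)ds$. So \eqref{hessG} and Lemma \ref{profile} give
\begin{equation}\label{ratio}
c\,\frac\mu a\,I\le D^2G\le\frac CaI\quad\mbox{on }U,
\end{equation}
with constants that depend on $\ell$. Since $a=O(\mu)$, we get $D^2G\ge4c_\ell I$ for some $c_\ell>0$.

\medskip
\noindent{\bf Step 2 -} In the coordinates $(t,z)$, the surface is $\mathcal S=\{(t,\gamma(t,\theta))\}$. Each of its points with $t\ge-\ell$ is the center of a ball of radius $1/K(t)$ on which there is a smooth function $g_0$, with controlled $C^2$ norm, such that
\[
g_0=0\quad\mbox{and}\quad D_zg_0=k\gamma_1\nu\quad\mbox{on }\mathcal S,\qquad|k|\ge1/K(t).
\]
Indeed, near the double curve, $\mathcal S$ consists of two transversal graphs $z_2=w(t,\pm z_1)$, and we take $g_0=\big(z_2-w(t,z_1)\big)\big(z_2-w(t,-z_1)\big)$. In this case $k$ is smooth and even. Elsewhere $|\gamma_1|\ge1/K$, a small ball meets only one sheet, and we take the defining function of that sheet as a graph. The bounds do not depend on $\ell$, because $\gamma$ is controlled in $C^2$. Note that $D(ag_0)=k\gamma_1N$ on $\Sigma_1$.

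Fix a point $p=Y(t,\theta)$ of the horn. Multiplying $g_0$ by a cut-off and by the constant $1/k(t,\theta)$, we obtain a function $g$ that vanishes on all of $\mathcal S$ and has $D(ag)=\gamma_1N$ at $p$. We may assume that $g$ is supported at times below $(t+T)/2$. Then \eqref{hess} and \eqref{hessG} give $\pm D^2(ag)\le K(t)D^2G$ on $U$. Define
\[
G_p:=G+\eta(t,\theta)\,ag ,
\]
where $\eta(t,\theta)$ is a constant. By \eqref{small}, $G_p=G+o(1)$ and $D^2G_p\ge\frac12D^2G$ on $U$. Moreover $G_p=f$ on $\Sigma_1$ and $DG_p(p)=V(p)$. Since $U$ is convex, $\mathcal B(p,p')\ge c_\ell|p-p'|^2$ for all $p'\in\Sigma_1$. For points $p$ with $t\le-\ell$, we use $G$ itself.

\medskip
\noindent{\bf Step 3 -} Near any point of the horn, $\eta/k$ extends from $\Sigma_1$ to a smooth function $\widetilde\eta$. At a double point this holds because the two sheets are transversal and $\eta/k$ is even, so that its two values agree along the double curve. Then $G+\widetilde\eta\,ag_0$ extends the jet. As in Step 2, the matrix field
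\begin{equation}\label{Aloc}
A_{\rm loc}:=D^2G+\widetilde\eta\,D^2(ag_0)\quad\mbox{satisfies}\quad\tfrac12D^2G\le A_{\rm loc}\le2D^2G
\end{equation}
in a small neighborhood. At a double point $g_0$ vanishes to first order, so the Hessian of the extension equals $A_{\rm loc}\ge2c_\ell I$.

Finally, for $p$ on the horn, let $p^\flat=\bar p-\sqrt{2\ell}\,n_1$. This point lies in $U\cap\{t=-\ell\}$, where $G$ has the same jet as $|\cdot|^2/2$. The convexity of $G$ and of $G_p$ gives
\[
f(p)\ge p^\flat\cdot p-\tfrac12|p^\flat|^2,\qquad f(p)+V(p)\cdot(p^\flat-p)\le\tfrac12|p^\flat|^2+o(1).
\]
Together with \eqref{foot} and $\bar p\cdot n_1=1$, these yield \eqref{lower} and \eqref{upper}.
\end{proof}

\section{Assembling the solution}\label{assembly}

Applying $-R$ to $p$ and $V$, and $R$ to the normal, we obtain surfaces $\Sigma_2,\Sigma_3,\Sigma_4$, with tips $p_2^*,p_3^*,p_4^*$. Remove from the central body the parts $t>-\ell$ of the four collars, and call what remains the \emph{core}. Let $E$ be the union of the core, the four horns and $Z_*=\{p_1^*,\dots,p_4^*\}$. This is a compact set. By \eqref{tip}, the points of $Z_*$ are not coplanar.

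\begin{proof}[Proof of Theorem \ref{main}]
\noindent{\bf Step 1 -} \emph{The integrand.}
We check the hypotheses of Lemma \ref{ext}. Condition (a) is already known for two points of the core, and for two points of the same $\Sigma_j$. In every other pair, one point lies on some horn and the other lies outside the corresponding $\Sigma_j$. We claim that $\mathcal B(p,p')\ge c>0$ for such pairs, if $\ell$ is small.

For points of the core put $\bar p=p$ and $s(p)=0$. Then \eqref{lower} holds trivially, and so does \eqref{upper} unless $p\in X(\mathcal P)$. Hence, if $p\notin X(\mathcal P)$, and $p'$ lies in the core or on the horn with index $i$,
\begin{equation}\label{cross}
\mathcal B(p,p')\ge\tfrac12|\bar p-\bar p'|^2+s(p')\,(1-n_i\cdot\bar p)-o(1)\big(1+s(p')\big).
\end{equation}
By Lemma \ref{flow}, the feet of the $j$th horn lie within $o(1)$ of the convex hull of $X(\partial_jM)$. By Proposition \ref{core}(i), this is a compact subset of the open $j$th face. So every point outside $\Sigma_j$, in the core or on another horn, has its foot in $\{n_j\cdot p\le1-c\}$, with $c$ independent of $\ell$. For the pairs under consideration this gives $|\bar p-\bar p'|\ge c$, and also $1-n_i\cdot\bar p\ge c$ when $p'$ lies on the $i$th horn. The claim then follows from \eqref{cross}.

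If instead $p\in X(\mathcal P)$, then $p'$ lies on a horn, $|\bar p'|\ge1$, and $|p|,|V(p)|\le1/10$. By \eqref{lower},
\[
\mathcal B(p,p')\ge\tfrac12|\bar p'|^2+s(p')-\tfrac1{10}\big(|\bar p'|+s(p')\big)-\tfrac1{50}-o(1)\big(1+s(p')\big)\ge\tfrac14 .
\]
This proves the claim, and we now fix $\ell$.

The claim also shows that each horn is at positive distance from the pieces outside its own $\Sigma_j$. So the jet is well defined and continuous on $E$, and (a) holds, the tips being included by continuity. As for (b), near points of the core that lie neither in $X(\mathcal P)$ nor on a horn we take $H=|p|^2/2$. Double points of the horns are covered by Proposition \ref{hornconvex}. Near all remaining points of $E\setminus Z_*$, the set $E$ is a smooth embedded surface. Lemma \ref{ext} now provides $W$, with $DW=V$ on $E$.

\medskip
\noindent{\bf Step 2 -} \emph{The solution.}
The parameter domains of the core and of the horns glue to a sphere with four punctures, $M'$. It carries a map $Y\colon M'\to E$, equal to $X$ on the core, and a local diffeomorphism $\omega\colon M'\to\Sp$, with $\omega\cdot dY=0$. We show that $\omega$ is injective.

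By \eqref{normal}, \eqref{small} and Lemmas \ref{flow} and \ref{profile}, the normals of the $i$th horn lie within $o(1)$ of $\Gamma_i$. As $t\to T$ we have $\gamma\to0$, $\rho v\to0$ and $b'\to b'_*$. So the normals of the first horn accumulate only at the directions of
\[
\arc(\phi)-b_*'\sin\phi\;n_1,\qquad|\phi|\le\Theta .
\]
These form an arc $\Gamma_1^*$ of a great circle. We may assume $\ell$ was chosen so small that the four arcs $\Gamma_i^*=R^{i-1}\Gamma_1^*$ are disjoint, and that $e_3$ has exactly one preimage under $\omega$. The complement of these arcs is connected, and over it $\omega$ is proper, hence a covering with one sheet. As $\omega$ is open and the arcs are nowhere dense, $\omega$ is injective on $M'$.

Thus $Y\circ\omega^{-1}$ is a gradient map on the open set $\omega(M')$. If a sequence in this set converges to a point of $\Gamma_i^*\setminus\omega(M')$, its preimages tend to the $i$th puncture. So $Y\circ\omega^{-1}$ extends continuously to a map $\widehat X$ on $\Sp$, with value $p_i^*$ at such points. Put
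\[
u(x):=x\cdot\widehat X(x/|x|).
\]
Then $Du=\widehat X(x/|x|)$ outside four planes, and by continuity in all of $\R^3\setminus\{0\}$. So $u$ is Lipschitz and not linear. The field $DW(Du)$ is bounded, and continuous away from the origin. By Propositions \ref{core} and \ref{solve}, it is smooth and divergence-free outside the four planes. It is therefore divergence-free in the sense of distributions, and $u$ solves \eqref{EL}.

\medskip
\noindent{\bf Step 3 -} \emph{Smoothness away from the origin.}
Call a function of $(t,\theta)$ \emph{tame} if it and each of its derivatives are bounded by some negative power of $\mu$ as $t\to T$. For $t\ge\ell$, the functions $\gamma$, $|\gamma_\theta|^{-1}$, $\nu$, $v$ and $\beta_1$ depend only on $\gc$. Their derivatives are controlled, so they are tame. The same holds for $1/\mu$ and, by their differential equations and Lemma \ref{profile}, for $\rho$, $1/\rho$ and $b'$. Hence $\omega$ is tame.

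The Jacobian of $\omega$ has absolute value $\rho\,\mathcal D\,|\gamma_\theta|/|N|^3$. By \eqref{saddle}, this is bounded below by a power of $\mu$. On the other hand, $da$ and $dY$ are products of $a$ with tame functions. By the chain rule, every derivative of $Y\circ\omega^{-1}$ of positive order is $O(a\mu^{-j})$ for some $j$, and so tends to zero as $t\to T$. Thus all derivatives of $\widehat X$ extend continuously across the arcs $\Gamma_i^*$, and $u\in C^\infty(\R^3\setminus\{0\})$.

\medskip
\noindent{\bf Step 4 -} \emph{General $d$ and $Z$.}
For $d>3$, regard $E$ as a subset of $\R^3\times\{0\}\subset\R^d$. The hypotheses of Lemma \ref{ext} still hold, after adding to each $H$ a large positive quadratic form in the new variables. The function $u(x_1,x_2,x_3)$ then solves \eqref{EL} for the resulting $W$. Finally, some invertible affine map $p\mapsto Bp+\xi$ sends $Z_*$ onto $Z$. We replace $u$ by $u(B^{T}x)+\xi\cdot x$, and $W$ by $W(B^{-1}(p-\xi))$.
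\end{proof}

\begin{proof}[Proof of Theorem \ref{nondiv}]
By the same affine change, we may take $Z=Z_*$. Where $Du\notin Z$ we have $\tr\big(D^2W(Du)D^2u\big)=0$. On a horn, the range of $D^2u$ is the tangent plane, and on that plane both $D^2W$ and $A_{\rm loc}$ restrict to $D^2G|_{\rm tan}-\eta\gamma_1\II$. Hence $\tr\big(A_{\rm loc}(Du)D^2u\big)=0$ as well.

By \eqref{ratio} and \eqref{Aloc}, $A_{\rm loc}/\tr A_{\rm loc}\ge c\mu I$. On $U$ we have $\dist(p,Z)\le Ca$, so Lemma \ref{profile} gives $\mu\ge c_\varepsilon\dist(p,Z)^\varepsilon$ for every $\varepsilon>0$. We use these normalized fields near the horns, the field $D^2W/\tr D^2W$ near the core, and $I/3$ outside $E$. A partition of unity on $\R^3\setminus Z$ produces $A$ with the required bounds, and the equation holds classically away from the origin.

No $C^2$ function touches $u$ at the origin. Indeed, by homogeneity $u$ would then lie on one side of a linear function, and $u(x)+u(-x)$ could not change sign. This is excluded by Proposition \ref{core}(iv).
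\end{proof}

\section{Final remarks}

We first comment on the type of degeneracy in Theorem \ref{main}. The integrand is uniformly convex, and by \eqref{hessG} and \eqref{Aloc} its Hessian blows up like $1/a$ in the direction of the cross-sections of the horns. So ellipticity is lost from above, as for the $p$-Laplacian with $p<2$ and as in the four-dimensional example of \cite{M1}. We do not know whether a singular minimizer exists for an integrand $W\in C^2(\R^3)$ whose Hessian is positive outside a finite set.

Next, besides the existence statement proved here, \cite{M1} contains the more specific conjecture that the function of Martinez-Maure is itself such a minimizer. Our construction produces a different function and does not decide that question.

\end{document}
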